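\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bM}{\overline{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
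\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ER}{Erd\H{o}s--R\'enyi}

\title{Graph Matching by a Noncommutative Quadratic Relaxation:\\
Universality for Dense Graphs at Every Constant Correlation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that dense graphs can be matched in polynomial time, without seeds and at every constant correlation, in any model whose edges carry enough entropy. Two unlabeled noisy copies of a random parent graph are observed. If the edges meeting each linear-size vertex set have min-entropy $\Omega(n^2)$, then one algorithm, which knows nothing else about the law of the parent, recovers the vertex correspondence up to an approximate automorphism. Recovery is exact if the conditional probability of each edge, given the previous ones, is bounded away from $0$ and $1$. This covers dense inhomogeneous random graphs with unknown edge probabilities, latent space and exponential random graph models, and random perturbations of an arbitrary graph. The algorithm solves a least squares problem over a noncommutative analogue of the Birkhoff polytope. The analysis is a compression argument: for every parent, the rows left unmatched can be approximately described with $O(\eps n^2)$ bits.
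\end{abstract}

\tableofcontents

\section{Introduction}

Graph matching asks for the relabeling of one graph that best aligns it with another. For weighted adjacency matrices $A,B\in\R^{n\times n}$, this is the \emph{quadratic assignment problem}
\begin{equation}\label{eq:QAP}
\max_{\pi}\ \ip{A}{B^\pi},\qquad B^\pi=(B_{\pi(i)\pi(j)})_{i,j\in[n]},
\end{equation}
over permutations $\pi$ of $[n]$. Since \eqref{eq:QAP} is NP-hard, one studies instances in which $A$ and $B$ are correlated through a latent permutation $\pi_*$.

Fan, Mao, Wu and Xu \cite{FMWX1,FMWX2} analyzed a regularized quadratic relaxation of \eqref{eq:QAP} and proved a universality theorem for it. When the entries are independent with a common mean and variance, and satisfy a moment condition, the relaxation recovers $\pi_*$ at correlation $1-1/\operatorname{polylog}(n)$. Networks met in applications have unequal and unknown edge probabilities, dependent edges, and a constant level of noise. This paper proves a universality theorem for dense graphs that allows all three.

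Our algorithm, which we call the NonCommutative Quadratic Relaxation (NCQR), is built on the following convex set. Given a set $S\subset[n]^2$ of candidate pairs, let $\cK(S)$ consist of the linear maps
\begin{equation}\label{eq:Phi}
\Phi(Z)=\sum_a X_aZY_a^\top,
\end{equation}
where the finitely many matrices $X_a,Y_a\in\R^{n\times n}$ vanish outside $S$ and satisfy
\begin{equation}\label{eq:constraints}
\sum_aX_aX_a^\top\preceq\bI,\qquad \sum_aX_a^\top X_a\preceq\bI,\qquad
\sum_aY_aY_a^\top\preceq\bI,\qquad \sum_aY_a^\top Y_a\preceq\bI.
\end{equation}
For a scale $\Lambda\ge1$, NCQR solves
\begin{equation}\label{eq:relax}
\min_{\Phi\in\cK(S)}\ \|A-\Lambda\Phi(B)\|_F^2,
\end{equation}
and reads off from the solution the similarity matrix
\begin{equation}\label{eq:W}
W_{ij}=\sum_a (X_a)_{ij}^2 .
\end{equation}
This is repeated for polynomially many sets $S$, and the resulting matrices $W$ are rounded to permutations.

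We work in the following model.

\begin{definition}[Common parent model]\label{def:model}
A \emph{parent} is a symmetric matrix $M\in[-1,1]^{n\times n}$ with zero diagonal. Given $M$ and a permutation $\pi_*$, we observe symmetric matrices $A,B\in[-1,1]^{n\times n}$ with zero diagonal such that the variables $\{A_{ij},B_{\pi_*(i)\pi_*(j)}:i<j\}$ are mutually independent and
\[
\E A_{ij}=\E B_{\pi_*(i)\pi_*(j)}=M_{ij}.
\]
The parent is unknown. If it is random, these conditions hold conditionally on it.
\end{definition}

The basic example starts from a graph $G$. Each of the two observed graphs contains a given edge of $G$ with probability $p_1$, and a given non-edge with probability $p_0$. Then $M_{ij}=p_0+(p_1-p_0)G_{ij}$ for $i\ne j$, and we speak of a \emph{channel with gap} $|p_1-p_0|$. An \ER\ graph $G$ and $p_0=0$ give the correlated \ER\ model of \cite{PG}. For a constant $q>0$, our results include the following choices of $G$.
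\begin{itemize}
\item Inhomogeneous graphs: the edges are independent, with arbitrary unknown probabilities in $[q,1-q]$.
\item Smoothed graphs: $G$ is obtained from an \emph{arbitrary} graph by flipping each pair independently with probability $q$.
\item Graphs with dependent edges: latent space, block and graphon models with connection probabilities in $[q,1-q]$, and dense exponential random graph models with any fixed parameters.
\end{itemize}

\begin{theorem*}[Informal statement]
Let $A$ and $B$ be obtained from a random graph $G$ through a channel with any constant positive gap. If the edges meeting each set of $\Omega(n)$ vertices have min-entropy $\Omega(n^2)$, then with high probability NCQR recovers $\pi_*$ in polynomial time, up to an approximate automorphism of $G$. In all the models listed above it recovers $\pi_*$ exactly.
\end{theorem*}

For \ER\ graphs, polynomial-time matching at constant correlation was achieved in \cite{MRT}, and then down to Otter's threshold in \cite{MWXY}. Ding and Li \cite{DL1,DL2} reached every constant correlation for Gaussian matrices and for \ER\ graphs of polynomial degree. There are constant-correlation algorithms for block models \cite{CR}, for Gaussian matrices with a small corrupted minor \cite{Li}, and for dense spherical geometric graphs \cite{HJLL}. Each of these analyses depends on the specific law of the graphs, and \cite{HJLL} lists inhomogeneity and general edge dependence as open directions. For unknown inhomogeneous probabilities, the closest result is that of Ding, Fei and Wang \cite{DFW}, which needs independent edges and correlation $1-O(\log^{-2}n)$. They suggested that constant correlation may suffice, and we confirm this for probabilities bounded away from $0$ and $1$. Smoothed graphs have been studied for the noiseless problem, graph isomorphism \cite{GRS,AKM}.

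In the generality considered here, the best previous method that we know of is the additive approximation scheme of Arora, Frieze and Kaplan \cite{AFK}, which takes time $n^{O(\log n)}$. It has been improved to polynomial time for graphs of bounded VC dimension \cite{DGNN}. Those form a class of entropy $o(n^2)$, so our result concerns the opposite regime. It has two limitations. It says nothing about sparse graphs, which \cite{FMWX2,DFW} do cover. Also, the exponent of the running time is large, and grows polynomially in $1/q$ and the inverse gap. Low-degree bounds \cite{DDL} suggest that some growth is unavoidable even for \ER\ graphs.

The analysis uses no distributional property of the parent. We prove that for \emph{every} $M$, the rows that NCQR fails to match are close to the rows of one of $e^{\eps n^2}$ fixed matrices. The reason is as follows. Optimality in \eqref{eq:relax} forces the fit $\Lambda\Phi(B)$ to use what $B_{\pi_*(i)\pi_*(j)}$ reveals about $A_{ij}$. If $\Phi$ puts almost no weight on the pair $(i,\pi_*(i))$, then this entry of $B$ must be redundant, which means that the fit has reconstructed $M_{ij}$ from the rest of $B$. A linear reconstruction that removes the noise in $B$ also works from a sparse sample of $M$. Finally, when $S$ has small density, $\Phi$ itself has a short approximate description. The sample and this description together encode the unmatched rows.

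As an optimization problem, \eqref{eq:relax} is a relative of the doubly stochastic relaxation of \eqref{eq:QAP} discussed in \cite[Section 6]{FMWX2}. For permutation matrices $\Pi_a$ and probabilities $w_a$, the choice $X_a=Y_a=\sqrt{w_a}\,\Pi_a$ makes $\Phi$ a mixture of relabelings, and $W=\sum_aw_a\Pi_a$ a general point of the Birkhoff polytope. The constraints \eqref{eq:constraints} are those of the semidefinite program of Naor, Regev and Vidick \cite{NRV} for the noncommutative Grothendieck inequality \cite{Pisier78}. They admit all orthogonal matrices, and it is the support restriction that makes $\cK(S)$ small.

Several ingredients are borrowed. Enumerating a constant number of seeds is the starting point of \cite{DL1}, and our rounding adapts the sampling method of \cite{AFK}. The scale $\Lambda$ is chosen by the energy increment argument familiar from regularity lemmas \cite{FK}. The covering bound for $\cK(S)$ combines truncation by fourth moments, as in \cite{Pisier78,HM}, with Maurey's empirical method \cite{Pisier81}. It plays the role that Grothendieck's inequality plays in the analysis of community detection in \cite{GV}.

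\paragraph{Organization}
Section~\ref{sec:results} specifies the algorithm, states the guarantees, and applies them to the models above. Section~\ref{sec:var} derives the variational inequality on which the analysis rests. Section~\ref{sec:tools} collects probabilistic tools, including the covering bound. Section~\ref{sec:proof} proves the main theorem, and Section~\ref{sec:round} analyzes the rounding. The covering bound is proved in Section~\ref{sec:cover}.

\paragraph{Notation}
For a matrix $Z$, we write $Z_i$ for its $i$th row, and $\|Z\|$, $\|Z\|_F$, $\|Z\|_*$ for its operator, Frobenius and nuclear norms. Vectors carry the Euclidean norm. Let $\ip{Z}{Z'}=\Tr(Z^\top Z')$, and let $\circ$ denote the entrywise product. For $n\times n$ matrices we often use
\[
|\ip{Z}{Z'}|\le\|Z\|\|Z'\|_*,\qquad \|Z\|_*\le\sqrt n\,\|Z\|_F,\qquad \|ZZ'\|_*\le\|Z\|_F\|Z'\|_F .
\]
For $U\subset[n]$, $D_U$ is the diagonal projection onto the coordinates in $U$. For a permutation $g$, $|g|$ is the number of points that it moves. The constants $C,c>0$, and those implicit in $\lesssim$, are universal.

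\section{Exact recovery guarantees for NCQR}\label{sec:results}

The algorithm has one parameter $\eps$, always taken to be the reciprocal of an integer. Set
\begin{equation}\label{eq:params}
k_0=\eps^{-20},\quad \theta=\eps^{10}3^{-k_0},\quad \nu=\theta^{14},\quad
K=\lceil2\eps^{-4}\log(2/\nu)\rceil,\quad K'=\lceil30\eps^{-2}\log n\rceil .
\end{equation}
These values are not optimized. NCQR consists of four steps.
\begin{enumerate}
\item \emph{Signs.} Replace each entry $x$ above the diagonal of $A$ and of $B$ by an independent $\pm1$ variable with mean $x/2$, and keep both matrices symmetric. The remaining steps use these sign matrices, still called $A$ and $B$.

\item \emph{Candidate pairs.} Let $P$ project onto the eigenvectors of $A$ whose eigenvalues exceed $\nu n$ in absolute value. Let $\widetilde A$ be $A(\bI-P)$ with its entries clipped to $[-1/\eps,1/\eps]$. For each $u,v\in[n]^K$, form
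\begin{equation}\label{eq:S}
S=\Big\{(i,j):\ \frac1K\sum_{k=1}^K\widetilde A_{iu_k}B_{jv_k}\ge4\eps\Big\}.
\end{equation}

\item \emph{Relaxation.} For each such $S$ and each $\Lambda\in\{1,3,\dots,3^{k_0-1}\}$, find a feasible point of \eqref{eq:relax} whose value is within $1$ of the minimum. Let $\cW$ be the family of the resulting matrices \eqref{eq:W}.

\item \emph{Rounding.} Draw $u_1,\dots,u_{K'}$ independently and uniformly from $[n]$. For each $W\in\cW$ and each choice of $v_k\in\{j:W_{u_kj}\ge\theta^2\}\cup\{\emptyset\}$, $k\le K'$, solve the linear assignment problem
\begin{equation}\label{eq:LAP}
\max_\pi\ \sum_{i=1}^n\ \sum_{k:\,v_k\ne\emptyset}A_{iu_k}B_{\pi(i)v_k}.
\end{equation}
Among the permutations obtained, output one, $\widehat\pi$, that maximizes $\ip{A}{B^{\pi}}$.
\end{enumerate}

The map $\Phi$, the matrix $W$ and the sums in \eqref{eq:constraints} are linear in the Gram matrix of the $2|S|$ vectors $((X_a)_{ij})_a$ and $((Y_a)_{ij})_a$, $(i,j)\in S$. So \eqref{eq:relax} is a semidefinite program. Its feasible set is bounded and contains a ball of radius $n^{-O(1)}$ around $\bI/(2n)$, and the ellipsoid method \cite{GLS} solves it to the required accuracy in polynomial time. The $i$th row sum of $W$ is $(\sum_aX_aX_a^\top)_{ii}\le1$, so each $v_k$ in Step~4 has at most $\theta^{-2}+1$ values. The total running time is therefore $n^{O(\eps^{-24})}$.

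Define the set of vertices that a similarity matrix leaves \emph{unmatched} by
\[
\cU(W)=\{i\in[n]:\ W_{i\pi_*(i)}<\theta^2\}.
\]
Our main result holds for every parent.

\begin{theorem}[Unmatched rows are compressible]\label{thm:main}
There is a universal constant $\eps_0>0$ with the following property. For each $\eps\le\eps_0$ and $n\ge n_0(\eps)$, there is a set $\cC$ of at most $e^{\eps n^2}$ matrices, depending only on $n$ and $\eps$, such that for every parent $M$ and every $\pi_*$, with probability at least $1-n^{-11}$,
\begin{equation}\label{eq:main}
\min_{W\in\cW}\ \min_{\Gamma\in\cC}\ \sum_{i\in\cU(W)}\|M_i-\Gamma_i\|^2\le60\,\eps n^2 .
\end{equation}
\end{theorem}

Automorphisms of the parent prevent identification of $\pi_*$. Following \cite{OWWZ}, we call $M$ \emph{$r$-asymmetric} if $\|M-M^g\|_F^2\ge rn|g|$ for every permutation $g$. The next statement is proved in Section~\ref{sec:round}.

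\begin{proposition}[Rounding]\label{prop:round}
Let $\alpha\ge\eps$ and $n\ge n_0(\eps)$, and put $\widehat g=\pi_*^{-1}\widehat\pi$. For every parent $M$ and every $\pi_*$, the following holds with probability at least $1-n^{-11}$. If some $W\in\cW$ has $|\cU(W)|\le\alpha n$, then
\begin{equation}\label{eq:round}
\|M-M^{\widehat g}\|_F^2\le300\,\alpha n^2,\qquad\text{and}\qquad
\widehat\pi=\pi_*\ \text{ if $M$ is $300\alpha$-asymmetric}.
\end{equation}
\end{proposition}

Call a random parent \emph{$(\alpha,h)$-diffuse} if, for every fixed $U\subset[n]$ with $|U|>\alpha n$ and every fixed matrix $Z$,
\begin{equation}\label{eq:diffuse}
\P\Big\{\sum_{i\in U}\|M_i-Z_i\|^2\le hn^2\Big\}\le e^{-hn^2}.
\end{equation}
This is the only property of the law of $M$ that is needed.

\begin{corollary}[Universality]\label{cor:universal}
Let $M$ be $(\alpha,h)$-diffuse, let $\eps\le\min(\eps_0,\alpha,h/60)$, and let $n\ge n_0(\eps)$. Then \eqref{eq:round} holds with probability at least $1-n^{-10}$.
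\end{corollary}

\begin{proof}
Apply \eqref{eq:diffuse} to every $U$ with $|U|>\alpha n$ and every $Z\in\cC$. Outside an event of probability $2^ne^{(\eps-h)n^2}\le2^ne^{-\eps n^2}$, all these sums exceed $hn^2\ge60\eps n^2$. The matrix $W$ attaining \eqref{eq:main} must then have $|\cU(W)|\le\alpha n$, and Proposition~\ref{prop:round} applies.
\end{proof}

We now verify the hypotheses in concrete models. Let $s,q\in(0,1]$. Call a random parent \emph{$(s,q)$-unpredictable} if, in some fixed ordering of the pairs $\{i,j\}$, the conditional law of each $M_{ij}$ given the earlier entries gives mass at most $1-q$ to every open interval of length $s$. For a channel with gap $s$, this says that each edge of $G$ has conditional probability in $[q,1-q]$, so that $G$ is a source in the sense of Santha and Vazirani \cite{SV}.

\begin{lemma}\label{lmm:models}
Let $\alpha\in(0,1)$ and $n\ge6$.
\begin{enumerate}[(a)]
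\item Let $M$ come from a random graph $G$ and a channel with gap at least $s$. Suppose that for every $U$ with $|U|>\alpha n$, the set of edges meeting $U$ takes no value with probability above $e^{-h_0n^2}$. Then $M$ is $(\alpha,h)$-diffuse for some $h=h(h_0,s)>0$.
\item An $(s,q)$-unpredictable parent is $(\alpha,\alpha qs^2/25)$-diffuse. Moreover, for each permutation $g$,
\begin{equation}\label{eq:asym}
\P\Big\{\|M-M^g\|_F^2<\frac{qs^2}{36}\,n|g|\Big\}\le e^{-qn|g|/72}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $U$ and $Z$. There are at least $|U|(n-1)/2\ge\alpha n^2/3$ pairs meeting $U$. Write each of them once as $(i,j)$ with $i\in U$, and call it a \emph{miss} if $|M_{ij}-Z_{ij}|\ge s/2$. On the event in \eqref{eq:diffuse} there are at most $4hn^2/s^2$ misses.

(a) Rounding $Z_{ij}$ to the nearer of $p_0,p_1$ predicts $G_{ij}$ correctly except at misses. For small $h$, the event therefore allows at most $(es^2/(4h))^{4hn^2/s^2}\le e^{h_0n^2/2}$ values of the set of edges meeting $U$. Taking also $h\le h_0/2$ proves the claim.

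(b) Suppose that each of $m$ events has conditional probability at least $q$ given the earlier ones. The number that occur then dominates a binomial variable, so it is at least $qm/2$ with probability at least $1-e^{-qm/8}$. Applied to the misses, this shows that the sum in \eqref{eq:diffuse} is at least $\alpha qs^2n^2/24$ with probability at least $1-e^{-\alpha qn^2/24}$.

For \eqref{eq:asym}, let $g$ act on unordered pairs. It moves every pair that contains a moved vertex, except for at most $|g|/2$ pairs whose endpoints it swaps. Thus it moves at least $|g|(n-2)/2\ge n|g|/3$ pairs. A cycle of length $l\ge2$ contains $\lfloor l/2\rfloor\ge l/3$ disjoint couples $\{e,g(e)\}$, so there are at least $n|g|/9$ disjoint couples in all. When the later entry of a couple is revealed, it differs from the earlier one by at least $s/2$ with conditional probability at least $q$. Each such couple contributes at least $s^2/2$ to $\|M-M^g\|_F^2$. The binomial bound gives \eqref{eq:asym}.
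\end{proof}

\begin{corollary}[Exact recovery at every constant correlation]\label{cor:exact}
Fix $s,q\in(0,1]$.
\begin{enumerate}[(a)]
\item There is an $\eps=\eps(s,q)$ such that for all large $n$ and every $(s,q)$-unpredictable parent, NCQR outputs $\pi_*$ with probability at least $1-2n^{-10}$. Its running time is $n^{\operatorname{poly}(1/s,1/q)}$.
\item Let $M$ be an $(s,q)$-unpredictable parent conditioned on an arbitrary event of probability $e^{-o(n^2)}$. For each $\delta>0$ there is an $\eps=\eps(s,q,\delta)$ such that, with probability $1-o(1)$, $\widehat\pi$ and $\pi_*$ differ on at most $\delta n$ vertices.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $r=qs^2/36$. At most $n^k$ permutations have $|g|=k$. For (a), \eqref{eq:asym} and a union bound show that $M$ is $r$-asymmetric with probability $1-e^{-\Omega(qn)}$. Apply Corollary~\ref{cor:universal} with $\alpha=r/300$ and $h=\alpha qs^2/25$.

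For (b), take $\alpha=r\delta/300$. Conditioning multiplies probabilities by at most $e^{o(n^2)}$. Hence $M$ is $(\alpha,\alpha qs^2/50)$-diffuse for large $n$, and with probability $1-o(1)$ every $g$ with $|g|>\delta n$ has $\|M-M^g\|_F^2>r\delta n^2$. By \eqref{eq:round}, $\widehat g$ is not such a permutation.
\end{proof}

\begin{remark}[Examples]
Part (a) covers the three families in the introduction. In a latent space model, the conditional probability of an edge is an average of numbers in $[q,1-q]$. The same holds for a law proportional to $\exp(n^2\sum_k\beta_k\,t(H_k,G))$, with finitely many fixed graphs $H_k$, fixed $\beta_k$ and homomorphism densities $t$, because one edge changes the exponent by $O(1)$.

The correlation may vary from pair to pair. Two $\mathrm{Bern}(p_{ij})$ variables with correlation $\rho_{ij}\ge\rho>0$ are conditionally independent $\mathrm{Bern}(M_{ij})$ variables, where $M_{ij}=p_{ij}+\sqrt{\rho_{ij}}(\xi_{ij}-p_{ij})$ and $\xi_{ij}\sim\mathrm{Bern}(p_{ij})$. For independent pairs with $p_{ij}\in[q,1-q]$, this parent is $(\sqrt\rho,q)$-unpredictable. Correlated Gaussian matrices with unit variances and arbitrary bounded common means are covered by taking entrywise signs.

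Part (b) covers hard constraints. One example is a uniformly random $d$-regular graph with $d/n$ bounded away from $0$ and $1$, since an \ER\ graph of that density is $d$-regular with probability $e^{-O(n\log n)}$ \cite{MW}.
\end{remark}

\begin{remark}[Deterministic parents]
Fix a channel with positive gap, let $\gamma>0$, and take $\eps$ small. Then all but $e^{\gamma n^2}$ of the $2^{\binom n2}$ graphs $G$ have the property that, with probability at least $1-n^{-11}$, some $W\in\cW$ gives weight at least $\theta^2$ to at least $\eps n$ true pairs. Indeed, for any other $G$, \eqref{eq:main} places $M$ within squared distance $61\eps n^2$ of a member of $\cC$ with some rows set to zero. The count in the proof of Lemma~\ref{lmm:models}(a) bounds the number of such graphs.
\end{remark}

In the rest of the paper we relabel $B$ so that $\pi_*$ is the identity. This loses no generality, because the algorithm commutes with relabeling, up to the choice among ties and near-minimizers, and the proofs allow any such choice. We always take $\eps$ below a small universal constant and $n$ large in terms of $\eps$.

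\section{Variational inequality}\label{sec:var}

We first record the operations that preserve the feasible set.

\begin{lemma}\label{lmm:closure}
The set $\cK(S)$ is convex and symmetric about the origin. If $\Phi\in\cK(S)$ and $U,V\subset[n]$, then $Z\mapsto D_U\Phi(Z)D_V$ belongs to $\cK(S)$. If $(i,i)\in S$ for all $i\in U\cup V$, then so does $Z\mapsto D_UZD_V$.
\end{lemma}

\begin{proof}
To represent $w\Phi+(1-w)\Phi'$, multiply the matrices representing $\Phi$ by $\sqrt w$, those representing $\Phi'$ by $\sqrt{1-w}$, and concatenate the two families. Replacing $X_a$ by $-X_a$ gives $-\Phi$. Replacing $(X_a,Y_a)$ by $(D_UX_a,D_VY_a)$ preserves the support and \eqref{eq:constraints}. For the last claim, use the single pair $(D_U,D_V)$.
\end{proof}

The following deterministic inequality is the only use we make of optimality. It says that the residuals of $A$ and of $B$, with respect to the same fit, have almost no positive correlation.

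\begin{proposition}\label{prop:var}
Let $A,B\in[-1,1]^{n\times n}$ have zero diagonal, and let $n^2\ge k_0$. For every $S$ there is a $\Lambda\in\{1,3,\dots,3^{k_0-1}\}$ with the following property. If $\Phi\in\cK(S)$ is within $1$ of the minimum in \eqref{eq:relax} and $Q=\Lambda\Phi(B)$, then for all $U,V\subset\{i:(i,i)\in S\}$,
\begin{equation}\label{eq:var}
\ip{A-Q}{D_U(B-Q)D_V}\le6n^2/\sqrt{k_0}.
\end{equation}
\end{proposition}

\begin{proof}
Let $f(\Lambda)$ be the minimum in \eqref{eq:relax}. Since $0\in\cK(S)$, we have $0\le f\le n(n-1)$. By telescoping, one of the $k_0$ listed scales satisfies $f(\Lambda)-f(3\Lambda)\le n^2/k_0$. Fix this scale and put $\Delta=D_U(B-Q)D_V$. As $\|A-Q\|_F^2\le f(\Lambda)+1\le n^2$, we have $\|\Delta\|_F\le3n$.

Let $\eta=k_0^{-1/2}$. By Lemma~\ref{lmm:closure},
\[
Q+\eta\Delta=\Lambda\Phi(B)-\eta\Lambda D_U\Phi(B)D_V+\eta D_UBD_V
\]
is a combination of three maps in $\cK(S)$ applied to $B$, with coefficients of total absolute value at most $3\Lambda$. It therefore equals $3\Lambda\Phi'(B)$ for some $\Phi'\in\cK(S)$. Hence
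\[
f(3\Lambda)\le\|A-Q-\eta\Delta\|_F^2\le f(\Lambda)+1-2\eta\ip{A-Q}{\Delta}+9\eta^2n^2 .
\]
This gives $2\eta\ip{A-Q}{\Delta}\le11n^2/k_0$, and \eqref{eq:var} follows.
\end{proof}

\section{Tools from high-dimensional probability}\label{sec:tools}

\subsection{Concentration inequalities}

The following are the inequalities of Hoeffding, Hanson--Wright and Talagrand, and the standard norm bound. All four can be found in \cite{Ver}.

\begin{lemma}\label{lmm:conc}
Let $\xi$ be a vector of independent centered variables with $|\xi_e|\le2$, and let $t>0$.
\begin{enumerate}[(a)]
\item For a fixed vector $z$, $\P\{|\ip z\xi|>t\}\le2\exp(-ct^2/\|z\|^2)$.
\item For a fixed matrix $H$, $\P\{|\xi^\top H\xi-\E\xi^\top H\xi|>t\}\le2\exp(-c\min(t^2/\|H\|_F^2,\,t/\|H\|))$.
\item For a convex $L$-Lipschitz function $\varphi$, $\P\{|\varphi(\xi)-\E\varphi(\xi)|>t\}\le2\exp(-ct^2/L^2)$.
\item If $\xi$ lists the entries above the diagonal of a symmetric $n\times n$ matrix $N$ with zero diagonal, then $\|N\|\le C\sqrt n$ with probability at least $1-4e^{-n}$.
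\end{enumerate}
\end{lemma}

\subsection{Sparsification}

For $\kappa\in(0,1)$, let $\cZ_\kappa$ be the set of symmetric matrices with zero diagonal, entries in $\{0,\pm1/\kappa\}$, and at most $\kappa n^2$ nonzero entries above the diagonal. Then
\begin{equation}\label{eq:Zsize}
|\cZ_\kappa|\le(2e/\kappa)^{\kappa n^2}.
\end{equation}
The next lemma shows that a linear map which produces a fixed matrix from a noisy input also produces it from an input in this small set.

\begin{lemma}\label{lmm:sparse}
Let $B$ be symmetric with zero diagonal and independent $\pm1$ entries above the diagonal, and suppose that $\bM=\E B$ has entries in $[-1/2,1/2]$. For every fixed matrix $F$ and fixed linear map $\ell$ on $\R^{n\times n}$, there is a $Z\in\cZ_\kappa$ with
\[
\|F-\ell(Z)\|_*\le\frac{14}{\kappa}\,\E\|F-\ell(B)\|_* .
\]
\end{lemma}

\begin{proof}
Put $b=\E\|F-\ell(B)\|_*$. By Jensen's inequality, $\|F-\ell(\bM)\|_*\le b$. Let $\Xi$ be an independent symmetric matrix of uniform signs with zero diagonal. We use the contraction principle \cite[Theorem 4.4]{LT}: for fixed symmetric $R,R'$ with $|R_{ij}|\le|R'_{ij}|$ for all $i,j$, one has $\E\|\ell(\Xi\circ R)\|_*\le\E\|\ell(\Xi\circ R')\|_*$.

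Let $B'$ be an independent copy of $B$, and let $R_{ij}=|B_{ij}-B'_{ij}|$. Then $B-B'$ has the law of $\Xi\circ R$, and $\E R_{ij}=1-\bM_{ij}^2\ge3/4$ for $i\neq j$. Jensen's inequality and contraction give
\[
2b\ge\E\|\ell(B-B')\|_*\ge\E\|\ell(\Xi\circ\E R)\|_*\ge\tfrac34\,\E\|\ell(\Xi)\|_* .
\]

Now let $Z$ be symmetric with zero diagonal and independent entries above it, where $Z_{ij}=\operatorname{sign}(\bM_{ij})/\kappa$ with probability $\kappa|\bM_{ij}|$ and $Z_{ij}=0$ otherwise. Then $\E Z=\bM$. By symmetrization and contraction,
\[
\E\|\ell(Z-\bM)\|_*\le2\,\E\|\ell(\Xi\circ Z)\|_*\le\frac2\kappa\,\E\|\ell(\Xi)\|_*\le\frac{16b}{3\kappa}.
\]
Thus $\E\|F-\ell(Z)\|_*\le7b/\kappa$. The expected number of nonzero entries of $Z$ above the diagonal is at most $\kappa n^2/4$. By Markov's inequality, $Z$ has both required properties with probability at least $1/4$.
\end{proof}

\subsection{Covering bounds}

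For $\delta\in(0,1)$, the unit ball of any norm on $\R^d$ has a $\delta$-net of size at most $(3/\delta)^d$, by comparison of volumes.

\begin{lemma}[Low-rank matrices]\label{lmm:lowrank}
The $n\times n$ matrices of rank at most $r$ and Frobenius norm at most $1$ can be covered by $(6/\delta)^{2nr}$ Frobenius balls of radius $\delta$.
\end{lemma}

\begin{proof}
Write such a matrix as $Z_1Z_2^\top$, with $Z_1,Z_2\in\R^{n\times\lfloor r\rfloor}$, $\|Z_1\|\le1$ and $\|Z_2\|_F\le1$. Take a $(\delta/2)$-net for each factor in the corresponding norm.
\end{proof}

The main technical ingredient is a covering of $\cK(S)$ for sparse $S$. Let $T=\theta^{-6}$, which is an integer. We identify a tuple $(E_t,F_t)_{t\le T}$ of $n\times n$ matrices with the linear map
\begin{equation}\label{eq:Psi}
\Psi(Z)=\frac1T\sum_{t=1}^TE_tZF_t^\top .
\end{equation}

\begin{theorem}[Covering bound]\label{thm:cover}
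There is a set $\cT$ of at most $\exp(\theta^7n^2)$ tuples, depending only on $n$ and $\theta$, whose matrices have operator norm at most $1/\theta$, and which has the following property. Let $|S|\le4\nu n^2$, let $\Phi\in\cK(S)$ have similarity matrix $W$, let $U\subset\{i:W_{ii}<\theta^2\}$, and let $\|B\|_F\le n$. Then some $\Psi\in\cT$ satisfies
\begin{align}
\|\Phi(B)-\Psi(B)\|_*&\lesssim\theta n^{3/2},\label{eq:cover1}\\
\frac1T\sum_{t=1}^T\sum_{i\in U}\sum_{j=1}^n|(E_t)_{ii}(F_t)_{jj}|&\lesssim\theta n^2.\label{eq:cover2}
\end{align}
\end{theorem}

The proof is deferred to Section~\ref{sec:cover}. Each map in $\cT$ will be controlled outside an event of probability $\exp(-c\theta^6n^2)$, so $\cT$ is small enough for a union bound.

\section{Proof of correctness for NCQR}\label{sec:proof}

We now prove Theorem~\ref{thm:main}. Fix the parent $M$. From here on $A$ and $B$ are the sign matrices of Step~1, and we write
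\[
\bM=M/2,\qquad A=\bM+N,\qquad B=\bM+N'.
\]
The entries of $N$ and $N'$ above the diagonal are mutually independent, centered and bounded by $2$, with variance at most $1$. Let $\cE_1$ be the event that
\begin{equation}\label{eq:E1}
\|N\|+\|N'\|\le C\sqrt n,\qquad
\max_{i,j}|\ip{A_i}{B_j}-\ip{\bM_i}{\bM_j}|\le C\sqrt{n\log n}.
\end{equation}
Each $\ip{A_i}{B_j}$ is a sum of independent terms bounded by $1$, with mean $\ip{\bM_i}{\bM_j}$. Lemma~\ref{lmm:conc}(a) and (d) give $\P\{\cE_1\}\ge1-n^{-12}$.

\subsection{Candidate pairs}

We first show that one of the sets $S$ is sparse, and that the true pairs it omits belong to rows which are close to a matrix of bounded rank.

\begin{lemma}\label{lmm:mask}
On $\cE_1$, one of the sets $S$ in \eqref{eq:S} satisfies, with $V=\{i:(i,i)\in S\}$,
\begin{equation}\label{eq:mask}
|S|\le4\nu n^2,\qquad \|D_{V^c}(\bM-\bM P)\|_F^2\le7\eps n^2 .
\end{equation}
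\end{lemma}

\begin{proof}
Since $\|A\|_F\le n$, the projection $P$ has rank at most $\nu^{-2}$. Let $H=A(\bI-P)B/n$. As $\|A(\bI-P)\|\le\nu n$, we have
\begin{equation}\label{eq:Hoff}
\|H\|_F\le\nu n .
\end{equation}
For the diagonal entries, expanding $A_iPB_i^\top$ gives
\[
nH_{ii}-\|\bM_i(\bI-P)\|^2=\big(\ip{A_i}{B_i}-\|\bM_i\|^2\big)-N_iPB_i^\top-\bM_iP(N'_i)^\top .
\]
By \eqref{eq:E1}, $\|NP\|_F+\|N'P\|_F\lesssim\sqrt n/\nu$. Summing over $i$ and using Cauchy--Schwarz,
\begin{equation}\label{eq:Hdiag}
\sum_i\big|nH_{ii}-\|\bM_i(\bI-P)\|^2\big|\lesssim n^{3/2}\big(\sqrt{\log n}+1/\nu\big).
\end{equation}

Now fix $A$ and $B$. Draw $u\in[n]^K$ uniformly, take $v=u$, and let $\widehat H_{ij}$ be the average in \eqref{eq:S}. Clipping changes a number $x$ by at most $\eps x^2$, and each row of $A(\bI-P)$ has squared norm at most $n$. Hence $|\E_u\widehat H_{ij}-H_{ij}|\le\eps$. The $K$ terms of $\widehat H_{ij}$ are independent and bounded by $1/\eps$, so Hoeffding's inequality gives
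\[
\P_u\{|\widehat H_{ij}-H_{ij}|>2\eps\}\le2\exp(-K\eps^4/2)\le\nu .
\]
Call $(i,j)$ \emph{bad} when this deviation occurs. By Markov's inequality, some $u$ produces at most $3\nu n^2$ bad pairs, of which at most $3\nu n$ are diagonal. Take the corresponding $S$.

A pair in $S$ that is not bad has $H_{ij}\ge2\eps$. By \eqref{eq:Hoff} there are at most $\nu^2n^2/(4\eps^2)\le\nu n^2$ such pairs, which proves the first bound. If $i\notin V$ and $(i,i)$ is not bad, then $H_{ii}<6\eps$. So \eqref{eq:Hdiag} yields
\[
\sum_{i\notin V}\|\bM_i(\bI-P)\|^2\le6\eps n^2+3\nu n^2+o(n^2)\le7\eps n^2. \qedhere
\]
\end{proof}

\subsection{Uniform deviation bounds}

The set $S$ and the solution $\Phi$ depend on all of the noise, so we need estimates that hold for every member of $\cT$ at once. For $\Psi\in\cT$, $U,V\subset[n]$ and $\Lambda\in\{1,3,\dots,3^{k_0-1}\}$, define
\begin{equation}\label{eq:ellphi}
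\ell(Z)=D_U\Psi(Z)D_V,\qquad \varphi(Z)=\|D_U\bM D_V-\Lambda\ell(Z)\|_* ,
\end{equation}
and the deterministic numbers
\[
\mu=\E\ip{N'}{\ell(N')},\qquad \overline\varphi=\E\varphi(B).
\]
Let $\cE_2$ be the event that for all choices of $(\Psi,U,V,\Lambda)$,
\begin{align}
|\ip{N}{D_UBD_V}|+|\ip{N'}{D_U\bM D_V}|&\le\theta n^2,\label{eq:dev1}\\
|\ip{N}{\ell(B)}|+|\ip{N'}{\ell(B)}-\mu|&\le\theta n^2,\label{eq:dev2}\\
|\varphi(B)-\overline\varphi|&\le\Lambda\theta n^{3/2}.\label{eq:dev3}
\end{align}

\begin{lemma}\label{lmm:uniform}
We have $\P\{\cE_2\}\ge1-\exp(-c\theta^6n^2)$. If $\Psi$ and $U$ satisfy \eqref{eq:cover2}, then $|\mu|\lesssim\theta n^2$.
\end{lemma}

\begin{proof}
Fix $(\Psi,U,V,\Lambda)$, and note that $\|\ell(Z)\|_F\le\theta^{-2}\|Z\|_F$. Given $B$, the two terms involving $N$ are linear forms in the entries of $N$. The terms $\ip{N'}{D_U\bM D_V}$ and $\ip{N'}{\ell(\bM)}$ are linear forms in the entries of $N'$. All four coefficient vectors have norm at most $2n/\theta^2$.

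The remaining part of $\ip{N'}{\ell(B)}$ is $\ip{N'}{\ell(N')}$. This is a quadratic form in fewer than $n^2$ variables. Its matrix has operator norm at most $2/\theta^2$, and hence Frobenius norm at most $2n/\theta^2$. Finally, $\varphi(B)$ is a convex function of the entries of $N'$ above the diagonal, with Lipschitz constant at most $2\Lambda\sqrt n/\theta^2$.

By Lemma~\ref{lmm:conc}(a)--(c), each of \eqref{eq:dev1}--\eqref{eq:dev3} fails with probability at most $C\exp(-c\theta^6n^2)$. There are at most $k_04^n\exp(\theta^7n^2)$ choices of $(\Psi,U,V,\Lambda)$, and $\theta$ is small, so the first claim follows.

For $i\neq j$, we have $\E N'_{ij}N'_{kl}=0$ unless $\{k,l\}=\{i,j\}$. Therefore
\[
\mu=\frac1T\sum_{t=1}^T\ \sum_{i\in U,\ j\in V,\ i\ne j}\E[(N'_{ij})^2]\,\big((E_t)_{ii}(F_t)_{jj}+(E_t)_{ij}(F_t)_{ji}\big).
\]
The first products contribute $O(\theta n^2)$ by \eqref{eq:cover2}. The second contribute at most $\max_t\|E_t\|_F\|F_t\|_F\le n/\theta^2\le\theta n^2$ in absolute value.
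\end{proof}

\subsection{Denoising of the unmatched rows}

Assume from now on that $\cE_1\cap\cE_2$ holds, which has probability at least $1-n^{-11}$. Take $S$ and $V$ from Lemma~\ref{lmm:mask}, and then $\Lambda$ from Proposition~\ref{prop:var}. Let $\Phi$ and $W\in\cW$ be the output of Step~3 for this pair $(S,\Lambda)$. Set
\[
Q=\Lambda\Phi(B),\qquad U=\{i\in V:W_{ii}<\theta^2\}.
\]
Since $W$ vanishes outside $S$, we have $\cU(W)=U\cup V^c$. Take $\Psi\in\cT$ from Theorem~\ref{thm:cover}, and let $\ell,\varphi,\mu,\overline\varphi$ correspond to $(\Psi,U,V,\Lambda)$. By \eqref{eq:params}, $\Lambda\theta\le\eps^{10}$, so \eqref{eq:cover1} gives
\begin{equation}\label{eq:Qell}
\|D_UQD_V-\Lambda\ell(B)\|_*\lesssim\eps^{10}n^{3/2}.
\end{equation}

On the block $U\times V$, the fit $Q$ is almost uncorrelated with both noise matrices. Indeed, \eqref{eq:Qell}, \eqref{eq:E1}, \eqref{eq:dev2} and the bound on $\mu$ give
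\begin{equation}\label{eq:Qnoise}
|\ip{N}{D_UQD_V}|+|\ip{N'}{D_UQD_V}|
\lesssim\Lambda\theta n^2+(\|N\|+\|N'\|)\,\eps^{10}n^{3/2}\lesssim\eps^{10}n^2 .
\end{equation}
The bound for $N'$ is where we use that the vertices of $U$ are unmatched.

Substituting $A=\bM+N$ and $B=\bM+N'$ gives the identity
\[
\|D_U(\bM-Q)D_V\|_F^2=\ip{A-Q}{D_U(B-Q)D_V}-\ip{N}{D_U(B-Q)D_V}-\ip{N'}{D_U(\bM-Q)D_V}.
\]
The first term on the right is at most $6\eps^{10}n^2$, by Proposition~\ref{prop:var}. The other two are $O(\eps^{10}n^2)$, by \eqref{eq:dev1} and \eqref{eq:Qnoise}. Hence
\begin{equation}\label{eq:denoise}
\|D_U(\bM-Q)D_V\|_F\lesssim\eps^5n .
\end{equation}
Together with \eqref{eq:Qell}, this shows that $\varphi(B)\lesssim\eps^5n^{3/2}$. By \eqref{eq:dev3}, also $\overline\varphi\lesssim\eps^5n^{3/2}$.

The number $\overline\varphi$ is an expectation in which $(\Psi,U,V,\Lambda)$ is held fixed. We may therefore apply Lemma~\ref{lmm:sparse} to the matrix $D_U\bM D_V$ and the map $\Lambda\ell$, with $\kappa=\eps^2$. It provides a $Z\in\cZ_{\eps^2}$ such that
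\begin{equation}\label{eq:compress}
\|D_U\bM D_V-\Lambda D_U\Psi(Z)D_V\|_*\le C\eps^3n^{3/2}\le\eps^2n^{3/2}.
\end{equation}

\subsection{Construction of the codebook}

It remains to pass from the nuclear norm to the Frobenius norm, and to include the rows outside $V$. We first define $\cC$, with no reference to $M$ or to the data.

Consider all matrices $\Lambda'D_{U'}\Psi'(Z')D_{V'}$, where $\Lambda'$ is one of the $k_0$ scales, $U',V'\subset[n]$, $\Psi'\in\cT$ and $Z'\in\cZ_{\eps^2}$. For each of them, select one matrix of Frobenius norm at most $n$ within nuclear distance $\eps^2n^{3/2}$, if such a matrix exists. Let $\cF$ be the set of selected matrices. Let $\cL$ be a Frobenius $\eps n$-net for the matrices of rank at most $2\eps^2n$ and Frobenius norm at most $2n$. By \eqref{eq:Zsize} and Lemma~\ref{lmm:lowrank}, we may assume
\[
|\cF|\le k_04^n\exp(\theta^7n^2)\,(2e/\eps^2)^{\eps^2n^2},\qquad |\cL|\le(12/\eps)^{4\eps^2n^2}.
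\]
Let $\cC$ consist of the matrices
\begin{equation}\label{eq:codeword}
\Gamma=2\big[D_{U'}(F+L_1)D_{V'}+D_{U'}L_2^\top D_{(V')^c}+D_{(V')^c}L_2\big],
\end{equation}
with $U'\subset V'\subset[n]$, $F\in\cF$ and $L_1,L_2\in\cL$. Then $\log|\cC|\le C\eps^2\log(1/\eps)\,n^2\le\eps n^2$.

We now find a codeword close to $M$ on the rows $U\cup V^c$. Since $\|D_U\bM D_V\|_F\le n$, \eqref{eq:compress} shows that a matrix $F\in\cF$ was selected for $\Lambda D_U\Psi(Z)D_V$. The difference $R=D_U\bM D_V-F$ satisfies
\[
\|R\|_F\le2n,\qquad \|R\|_*\le2\eps^2n^{3/2}.
\]
At most $2\eps^2n$ singular values of $R$ exceed $\sqrt n$, and the squares of the others sum to at most $2\eps^2n^2$. So some $L_1\in\cL$ has $\|R-L_1\|_F\le3\eps n$, and hence
\begin{equation}\label{eq:block1}
\|D_U(\bM-F-L_1)D_V\|_F\le3\eps n .
\end{equation}
The matrix $\bM P$ has rank at most $\nu^{-2}\le2\eps^2n$ and Frobenius norm at most $n$, so it is within $\eps n$ of some $L_2\in\cL$. By \eqref{eq:mask} and the symmetry of $\bM$,
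\begin{equation}\label{eq:block2}
\|(\bM-L_2^\top)D_{V^c}\|_F=\|D_{V^c}(\bM-L_2)\|_F\le(\sqrt{7\eps}+\eps)\,n .
\end{equation}

Let $\Gamma$ be given by \eqref{eq:codeword} with $(U',V')=(U,V)$. The rows in $\cU(W)$ consist of the blocks $U\times V$, $U\times V^c$ and $V^c\times[n]$. Since $M=2\bM$, \eqref{eq:block1} and \eqref{eq:block2} give
\[
\sum_{i\in\cU(W)}\|M_i-\Gamma_i\|^2\le4\big(9\eps^2+2(\sqrt{7\eps}+\eps)^2\big)n^2\le60\,\eps n^2 .
\]
This proves Theorem~\ref{thm:main}. \qed

\section{Rounding to a permutation}\label{sec:round}

We prove Proposition~\ref{prop:round}, in the notation of Section~\ref{sec:proof}. We show that one of the assignment problems \eqref{eq:LAP} has an accurate solution, and then that the final selection preserves this accuracy.

\subsection{An accurate candidate}

Condition on $A$, $B$ and $\cW$. Suppose that $\cE_1$ holds, and fix $W\in\cW$ with $|\cU(W)|\le\alpha n$. The vertices $u_1,\dots,u_{K'}$ are still independent and uniform. Step~4 tries the choice $v_k=u_k$ for $u_k\notin\cU(W)$, and $v_k=\emptyset$ otherwise.

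By Hoeffding's inequality and $\alpha\ge\eps$, with probability at least $1-3n^{-13}$, at most $2\alpha K'$ of the $u_k$ lie in $\cU(W)$, and
\[
\max_{i,j}\Big|\frac1{K'}\sum_{k=1}^{K'}A_{iu_k}B_{ju_k}-\frac1n\ip{A_i}{B_j}\Big|\le\alpha .
\]
Combining these two facts with \eqref{eq:E1},
\[
\max_{i,j}\Big|\frac1{K'}\sum_{k:\,v_k\ne\emptyset}A_{iu_k}B_{jv_k}-\frac1n\ip{\bM_i}{\bM_j}\Big|\le4\alpha .
\]
Let $g$ solve \eqref{eq:LAP} for this choice. Its score is at least that of the identity, and the two scores differ in only $|g|$ rows. Since $g$ is a permutation, it follows that
\[
\sum_i\|\bM_i-\bM_{g(i)}\|^2=2\sum_i\big(\ip{\bM_i}{\bM_i}-\ip{\bM_i}{\bM_{g(i)}}\big)\le16\,\alpha n|g| .
\]
The left side is the squared change in $\bM$ when its rows are permuted. By symmetry, permuting its columns causes the same change. The triangle inequality and $M=2\bM$ now give
\begin{equation}\label{eq:candidate}
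\|M-M^g\|_F^2\le256\,\alpha n|g| .
\end{equation}
In particular, $g$ is the identity if $M$ is $300\alpha$-asymmetric.

\subsection{Selection among the candidates}

For any permutation $\pi$, the difference $\ip{A}{B^\pi}-\ip{A}{B}$ has mean $-\frac12\|\bM-\bM^\pi\|_F^2=-\frac18\|M-M^\pi\|_F^2$. It equals
\[
2\sum_eA_eB_{\pi(e)}-2\sum_eA_eB_e,
\]
where $e$ runs over the at most $n|\pi|$ unordered pairs containing a vertex moved by $\pi$. Each of the two sums has independent $\pm1$ terms. Apply Hoeffding's inequality to each, and take a union bound over the at most $n^k$ permutations with $|\pi|=k$. With probability at least $1-n^{-12}$, all $\pi$ then satisfy
\[
\Big|\ip{A}{B^\pi}-\ip{A}{B}+\frac18\|M-M^\pi\|_F^2\Big|\le C|\pi|\sqrt{n\log n}.
\]
Since $\ip{A}{B^{\widehat\pi}}\ge\ip{A}{B^g}$, we obtain
\[
\|M-M^{\widehat\pi}\|_F^2\le\|M-M^g\|_F^2+C(|g|+|\widehat\pi|)\sqrt{n\log n}.
\]
By \eqref{eq:candidate}, the right side is at most $300\alpha n^2$. If $M$ is $300\alpha$-asymmetric, then $g$ is the identity, and the display gives $300\alpha n|\widehat\pi|\le C|\widehat\pi|\sqrt{n\log n}$. For large $n$ this forces $|\widehat\pi|=0$. The failure probabilities sum to less than $n^{-11}$, which proves Proposition~\ref{prop:round}. \qed

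\section{Proof of the covering bound}\label{sec:cover}

We prove Theorem~\ref{thm:cover}. The map $\Phi$ is written as a Gaussian expectation, the Gaussian matrices are truncated, and the expectation is replaced by an average of $T$ samples. Before truncation each sample has at most $4\nu n^2$ nonzero entries, which is what makes its description short.

\subsection{Gaussian representation and truncation}

Let $\gamma_a$ be independent standard Gaussian variables, and set $X=\sum_a\gamma_aX_a$ and $Y=\sum_a\gamma_aY_a$. These matrices vanish outside $S$, and
\[
\Phi(B)=\E[XBY^\top],\qquad \E X_{ij}^2=W_{ij},\qquad \E[X^\top X]\preceq\bI,\qquad \E[Y^\top Y]\preceq\bI .
\]
In particular, $\E\|X\|_F^2$ and $\E\|Y\|_F^2$ are at most $n$, while $\E\|XB\|_F^2$ and $\E\|BY^\top\|_F^2$ are at most $n^2$. By Wick's formula,
\[
\E\Tr(XX^\top)^2=\Tr\Big(\sum_aX_aX_a^\top\Big)^2+\Tr\Big(\sum_aX_a^\top X_a\Big)^2+\sum_{a,b}\Tr(X_aX_b^\top)^2 ,
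\]
where each square is taken before the trace. The last sum is at most $\sum_{a,b}\|X_aX_b^\top\|_F^2$, which equals the middle term. So \eqref{eq:constraints} bounds the total by $3n$.

Let $\chi(Z)$ be obtained from $Z$ by replacing each singular value $\sigma$ with $\min(\sigma,1/\theta)$. This is the Euclidean projection onto the operator-norm ball of radius $1/\theta$, so it is $1$-Lipschitz in Frobenius norm. Also $\chi(Z)^\top\chi(Z)\preceq Z^\top Z$. Since $(\sigma-1/\theta)_+^2\le\theta^2\sigma^4$, the fourth moment bound gives
\begin{equation}\label{eq:trunc}
\E\|X-\chi(X)\|_F^2\le3\theta^2n,
\end{equation}
and the same holds for $Y$. Write
\[
XBY^\top-\chi(X)B\chi(Y)^\top=(X-\chi(X))\,BY^\top+\chi(X)B\,(Y-\chi(Y))^\top .
\]
We bound the nuclear norm of each product by the Frobenius norms of its two factors, and use $\|\chi(X)B\|_F\le\|XB\|_F$. By Cauchy--Schwarz and \eqref{eq:trunc},
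\begin{equation}\label{eq:bias}
\big\|\Phi(B)-\E[\chi(X)B\chi(Y)^\top]\big\|_*\le2\sqrt3\,\theta n^{3/2}.
\end{equation}

\subsection{Sampling}

Let $(X^{(t)},Y^{(t)})_{t\le T}$ be independent copies of $(X,Y)$, and define
\[
\zeta_t=\Big(\sum_{i\in U}(X^{(t)}_{ii})^2\Big)^{1/2}+\|X^{(t)}-\chi(X^{(t)})\|_F+\theta^2\sqrt n,
\qquad \zeta'_t=\|Y^{(t)}\|_F+\theta^2\sqrt n .
\]
We claim that some realization satisfies
\begin{align}
\max_t\ \max\big(\|X^{(t)}\|_F^2,\|Y^{(t)}\|_F^2\big)&\le20Tn,\label{eq:s1}\\
\Big\|\frac1T\sum_t\chi(X^{(t)})B\chi(Y^{(t)})^\top-\E[\chi(X)B\chi(Y)^\top]\Big\|_F&\le10\,\theta n,\label{eq:s2}\\
\frac1T\sum_t\zeta_t\zeta'_t&\le80\,\theta n.\label{eq:s3}
\end{align}
Indeed, the $2T$ squared norms in \eqref{eq:s1} have mean at most $n$. Each summand in \eqref{eq:s2} has Frobenius norm at most $n/\theta^2$, so the left side has mean at most $n/(\theta^2\sqrt T)=\theta n$. Since $\sum_{i\in U}W_{ii}\le\theta^2n$, \eqref{eq:trunc} gives $(\E\zeta_t^2)^{1/2}\le4\theta\sqrt n$. Also $(\E(\zeta'_t)^2)^{1/2}\le2\sqrt n$, so the left side of \eqref{eq:s3} has mean at most $8\theta n$. By Markov's inequality, each of the three bounds fails with probability at most $1/10$. Fix a realization where all of them hold.

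\subsection{Discretization}

Let $k=\lceil4\nu n^2\rceil$. For each set of $k$ positions, take a Frobenius $\theta^2\sqrt n$-net of the matrices that are supported there and have Frobenius norm at most $\sqrt{20Tn}$. Let $\cX$ be the union of these nets. The volume bound gives
\[
|\cX|\le\binom{n^2}{k}\Big(\frac{3\sqrt{20T}}{\theta^2}\Big)^k\le\exp\big(C\theta^{14}\log(1/\theta)\,n^2\big).
\]
Let $\cT$ be the set of all tuples $(E_t,F_t)_{t\le T}$ with entries in $\chi(\cX)$. It depends only on $n$ and $\theta$, its matrices have operator norm at most $1/\theta$, and
\[
\log|\cT|\le2T\log|\cX|\le C\theta^8\log(1/\theta)\,n^2\le\theta^7n^2 .
\]

By \eqref{eq:s1} and $|S|\le k$, each $X^{(t)}$ and $Y^{(t)}$ is within $\theta^2\sqrt n$ of a point of $\cX$. Applying $\chi$ to these points gives $E_t,F_t\in\chi(\cX)$ with
\begin{equation}\label{eq:netclose}
\|E_t-\chi(X^{(t)})\|_F\le\theta^2\sqrt n,\qquad \|F_t-\chi(Y^{(t)})\|_F\le\theta^2\sqrt n .
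\end{equation}
Let $\Psi\in\cT$ be the corresponding map \eqref{eq:Psi}. Replacing one factor at a time,
\[
\big\|E_tBF_t^\top-\chi(X^{(t)})B\chi(Y^{(t)})^\top\big\|_*\le2\cdot\theta^2\sqrt n\cdot\frac n\theta=2\theta n^{3/2}.
\]
Together with \eqref{eq:bias} and \eqref{eq:s2}, this proves \eqref{eq:cover1}. Finally, \eqref{eq:netclose} and Cauchy--Schwarz give
\[
\sum_{i\in U}|(E_t)_{ii}|\le\sqrt n\,\zeta_t,\qquad \sum_{j=1}^n|(F_t)_{jj}|\le\sqrt n\,\zeta'_t .
\]
So \eqref{eq:cover2} follows from \eqref{eq:s3}, and Theorem~\ref{thm:cover} is proved. \qed

\end{document}
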